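# The Szegő–Weinberger inequality on Cartan–Hadamard manifolds holds exactly in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a bounded domain in a complete simply connected n-manifold with sectional curvature at most κ ≤ 0. We determine whether its first positive Neumann eigenvalue is bounded by that of the ball of equal volume in constant curvature κ. For n = 2 it is, for domains of any topology. The sharp bounds for the harmonic mean of the first two eigenvalues and for the Aharonov–Bohm ground state also hold. For every n ≥ 3 there is no bound at all: geodesically convex domains of prescribed volume can have arbitrarily large first eigenvalue.

## 1. Introduction

Domains are bounded and connected. We write 0 = μ₀ < μ₁ ≤ μ₂ ≤ … for the Neumann eigenvalues of a domain Ω. We write Ω\* for the geodesic ball of volume |Ω| in the simply connected space form of curvature κ.

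Szegő [22] (simply connected planar domains) and Weinberger [25] (all Euclidean domains) proved that

$$\mu_1(\Omega)\le\mu_1(\Omega^*).\tag{SW}$$

**Question.** Does (SW) hold for all domains in a complete simply connected manifold with sec ≤ κ ≤ 0?

This is the Neumann counterpart of the Cartan–Hadamard isoperimetric problem. The isoperimetric comparison is classical for n = 2 and is Kleiner's theorem [16] for n = 3. A proof in all dimensions was recently announced [20]. It implies the Faber–Krahn inequality for the Dirichlet eigenvalue, but gives no information on (SW).

### Previous results

*Symmetric spaces.* Inequality (SW) holds in hyperbolic space and in a hemisphere (Ashbaugh–Benguria [2]; see also Xu [26]). Aithal and Santhanam [1] proved an analogue in rank-one symmetric spaces. Bucur, Martinet and Nahon [6] treated spherical domains that avoid a cap of the same volume. Harmonic-mean versions in space forms were proved recently in [14, 27]. On the sphere some restriction is necessary [5, 15, 21].

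*Variable curvature.* Wang [24] and Verma [23] proved μ₁(Ω) ≤ Cμ₁(Ω\*) under sec ≤ κ, with a constant that also depends on a lower Ricci bound and on the diameter of Ω. Colbois and Maerten [11] proved μₖ ≤ Aₙa² + Bₙ(k/|Ω|)^{2/n} when Ric ≥ −(n−1)a².

*Simply connected surfaces.* Bandle [3] proved (SW) for topological disks with Gaussian curvature K ≤ κ and κ|Ω| ≤ 2π. The area restriction was relaxed by Langford and Laugesen [17] and removed by Provenzano and Savo [21]. Michetti, Provenzano and Savo [18] proved the corresponding inequality for Aharonov–Bohm eigenvalues, following the constant-curvature results of [12]. Harmonic-mean refinements are in [10, 15].

In variable curvature, all these sharp surface results require Ω to be simply connected. The results in higher dimensions require a lower curvature bound.

### New results

We answer the Question in every dimension.

**Theorem 1.** *Let n ≥ 3. There is cₙ > 0 with the following property. For every T ≥ 10 there are a complete smooth metric on ℝⁿ with sec ≤ −1 and a Lipschitz domain Ω with geodesically convex closure such that*

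$$\operatorname{diam}\Omega\le2,\qquad|\Omega|\ge c_nT,\qquad\mu_1(\Omega)\ge c_n .$$

*Consequently, for every κ ∈ ℝ and V > 0, the supremum of μ₁ over convex domains of volume V in n-dimensional Cartan–Hadamard manifolds with sec ≤ κ is infinite.*

Thus (SW) fails even up to a constant factor. The lower Ricci bound in [11, 23, 24] cannot be replaced by any upper bound on the sectional curvature.

For the two-dimensional result, let Σ be a smooth compact Riemannian surface diffeomorphic to a disk. Let Ω be its interior with finitely many (possibly no) disjoint smooth closed disks removed. We call the removed disks *holes*.

Let p ∈ Σ∖∂Ω, and let A be a smooth closed real 1-form on Σ∖{p} with circulation 2πν around p. The Aharonov–Bohm ground state energy is

$$\lambda_1(\Omega,p,\nu)=\inf_{u\ne0}\frac{\int_\Omega|du-iuA|^2}{\int_\Omega|u|^2}.$$

By gauge invariance it does not depend on the choice of A. The pole p may lie in a hole.

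**Theorem 2.** *Suppose that K ≤ κ on Σ and that*

$$\kappa\,(|\Omega|+|\Sigma|)\le4\pi ,\tag{1}$$

*which is automatic for κ ≤ 0. Let o be the center of Ω\*. Then*

$$\frac1{\mu_1(\Omega)}+\frac1{\mu_2(\Omega)}\ge\frac2{\mu_1(\Omega^*)},\tag{2}$$

*and in particular (SW) holds. Moreover, for every p ∈ Σ∖∂Ω and ν ∉ ℤ,*

$$\lambda_1(\Omega,p,\nu)\le\lambda_1(\Omega^*,o,\nu).\tag{3}$$

*Equality holds in (2) if and only if Ω is isometric to Ω\*. It holds in (3) if and only if (Ω, p) is isometric to (Ω\*, o).*

**Corollary 3.** *Inequalities (SW), (2) and (3) hold in the following cases.*

*(a) Ω is any smooth domain in a complete simply connected surface with K ≤ κ ≤ 0, and Σ is the region bounded by its outer boundary curve.*

*(b) Ω ⊂ S² is a smooth domain, κ = 1, some component of S²∖Ω has area at least |Ω|, and Σ is the closure of the complement of that component.*

In dimension two, part (b) replaces the omitted cap of [2, 6] by an omitted connected set of any shape. For κ > 0 we do not claim that condition (1) is optimal.

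## 2. Dimension at least three

Put m = n − 1 ≥ 2. In this section c and C denote positive constants depending only on n.

The domain will be a one-parameter stack of m-dimensional hyperbolic balls. Almost all its volume lies near their boundary spheres, so a function of small energy is nearly constant on each sphere. The metric is chosen so that any two of these spheres are joined by a family of paths of large conductance. The stack therefore behaves like a complete graph rather than an interval.

### 2.1. A family of negatively curved metrics

Let X = {q ∈ ℝᵐ : |q| < 1} carry the Klein metric g_X of curvature −1, and put ρ(q) = (1−|q|²)^{−1/2}. The following lemma is a variant of the Bishop–O'Neill construction [4]. It allows arbitrary dependence on the fiber variable y.

**Lemma 4.** *Let β(q,y) be smooth on X×ℝ, with inf β > 0, and convex in q in the Euclidean sense. Then*

$$g=g_X+B^2dy^2,\qquad B=\rho\beta,$$

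*is complete and has sec ≤ −1.*

*Proof.* Completeness follows from inf B > 0.

The map q ↦ P = ρ(q)(1,q) identifies X with the hyperboloid. For fixed y, the function B is the restriction to the hyperboloid of

$$\hat\beta(P_0,P')=P_0\,\beta(P'/P_0,y),$$

which is convex and homogeneous of degree one. A unit-speed geodesic of the hyperboloid satisfies $\ddot P=P$. Along it,

$$\ddot B=D^2\hat\beta(\dot P,\dot P)+D\hat\beta\cdot P\ge B .$$

Hence Hess_X B ≥ B g_X.

The leaves X×{y} are totally geodesic, because they are orthogonal to ∂_y and their metric does not depend on y. Their unit normal N = B⁻¹∂_y is therefore parallel along them. Along a geodesic in a leaf with unit tangent ξ, the field ∂_y = BN is a Jacobi field. Thus

$$\sec(\xi,N)=-\operatorname{Hess}_XB(\xi,\xi)/B\le-1 .$$

Every 2-plane has an orthonormal basis ξ, (cos t)η + (sin t)N, with ξ and η orthonormal and tangent to a leaf. By the Gauss and Codazzi equations its curvature is −cos²t + sin²t · sec(ξ,N) ≤ −1. ∎

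### 2.2. The example

Fix T ≥ 10 and define

$$b=Te^T,\qquad\sigma(q)=b\left(\tfrac14-|q|^2\right),$$

$$\beta(q,y)=Tb\,e^{-2\sigma}+T\,e^{-\sigma}\cosh\big(T(y-q_1)\big).\tag{4}$$

As a function of q, β is a sum of three exponentials of convex functions, so it is convex. Also β ≥ Te^{−b/4}. Lemma 4 gives a Cartan–Hadamard metric g on X×ℝ ≅ ℝⁿ with sec ≤ −1. Set

$$\Omega=U\times I,\qquad U=\{|q|<\tfrac12\},\qquad I=(-\tfrac14,\tfrac14).$$

Write q = rω with ω ∈ S := S^{m−1}. The first term of (4) increases with r. The logarithmic r-derivative of the second term is at least 2br − T. So β increases with r for r ≥ 1/2. Since exp(T²/4b) ≤ 2, we also have

$$\beta(r\omega,y)\le2\beta(r'\omega,y)\qquad(0\le r\le r'<1).\tag{5}$$

On Ω we have σ ≥ 0 and cosh(T(y−q₁)) ≤ e^T. Hence β ≤ 2Tb e^{−σ} there. Since r^{m−1} ≤ r and |dσ| = 2br dr,

$$\int_0^{1/2}\beta(r\omega,y)\,r^{m-1}dr\le T\qquad(\omega\in S,\ y\in I).\tag{6}$$

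**Convexity.** Project q radially onto Ū, and project y onto Ī. The first map is the hyperbolic nearest-point projection onto a ball, so it is 1-Lipschitz. It also does not increase B. We thus obtain a 1-Lipschitz retraction of (X×ℝ, g) onto the closure of Ω. Minimizing geodesics are unique, so this closure is geodesically convex.

**Diameter.** The hyperbolic radius of U is ½ log 3. On the segment {0}×I we have B ≤ 2Tb e^{−b/4} ≤ 1. Joining points through this segment gives diam Ω ≤ log 3 + ½ < 2.

### 2.3. A uniform Poincaré inequality

On U, the metric g_X is comparable to the Euclidean metric, and ρ is comparable to 1. Up to factors depending only on n, the volume measure of Ω is therefore β dq dy, and the Dirichlet energy is

$$E(u)=\int_I\int_U\left(\beta|\nabla_qu|^2+\beta^{-1}u_y^2\right)dq\,dy .$$

**Proposition 5.** *For every real function u that is smooth on the closure of Ω, there is α ∈ ℝ such that*

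$$\int_I\int_U\beta\,|u-\alpha|^2\,dq\,dy\le C\,E(u).$$

*Proof.* In the collar 0 ≤ σ ≤ 2T we use the coordinates (σ, ω, y). There

$$0\le\tfrac12-r\le2\sigma/b\le4e^{-T}.$$

In particular r ≥ 1/4. Put x = x(ω) = ω₁/2. Then T|q₁ − x| ≤ 4Te^{−T} ≤ log 2, so in the collar

$$\tfrac12\cosh\big(T(y-x)\big)\le\cosh\big(T(y-q_1)\big)\le2\cosh\big(T(y-x)\big).\tag{7}$$

We also have

$$dq=\frac{r^{m-2}}{2b}\,d\sigma\,d\omega,\qquad|\nabla_qu|^2=4b^2r^2u_\sigma^2+r^{-2}|\nabla_\omega u|^2 .$$

Consequently

$$E(u)\ge c\int_I\int_S\int_0^{2T}\Big(b\beta\,u_\sigma^2+\frac\beta b|\nabla_\omega u|^2+\frac{u_y^2}{b\beta}\Big)\,d\sigma\,d\omega\,dy.\tag{8}$$

Let v(ω,y) be the value of u at σ = 0. Let $\bar v(y)$ be its mean over S, and let α be the mean of $\bar v$ over I.

*Step 1: v is nearly constant on each sphere.* For 0 ≤ σ ≤ 1 we have β ≥ e⁻²Tb. So (8) gives

$$\int_I\int_S\int_0^1\big(u_\sigma^2+|\nabla_\omega u|^2\big)\,d\sigma\,d\omega\,dy\le\frac CT\,E(u).$$

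The fixed cylinder [0,1]×S is connected because n ≥ 3. Its trace and Poincaré inequalities yield

$$\int_I\int_S|v-\bar v|^2\,d\omega\,dy\le\frac CT\,E(u).\tag{9}$$

*Step 2: v(ω,·) is nearly symmetric about x(ω).* Fix ω with x = x(ω) ∈ I. For 0 < s < ¼ − |x|, put

$$\sigma_s=\log b+Ts\le2T .$$

In the (σ,y)-plane, join (0, x−s) to (0, x+s) by three segments:

$$(0,x-s)\to(\sigma_s,x-s)\to(\sigma_s,x+s)\to(0,x+s).$$

On the first and last segments, (4) and (7) give

$$b\beta\ge\tfrac14\,bT\,e^{Ts-\sigma}=\tfrac14\,T\,e^{\sigma_s-\sigma},\qquad\text{so}\qquad\int_0^{\sigma_s}\frac{d\sigma}{b\beta}\le\frac4T .$$

On the middle segment they give

$$b\beta\le Te^{-2Ts}+2Te^{-Ts}\cosh\big(T(y-x)\big),$$

so

$$\int_{x-s}^{x+s}b\beta\,dy\le2Ts\,e^{-2Ts}+4e^{-Ts}\sinh(Ts)\le3 .$$

Apply the Cauchy–Schwarz inequality on each segment:

$$|v(\omega,x+s)-v(\omega,x-s)|^2\le\frac{12}T\sum_\pm\int_0^{2T}b\beta\,u_\sigma^2\Big|_{y=x\pm s}d\sigma+9\int_I\frac{u_y^2}{b\beta}\Big|_{\sigma=\sigma_s}dy .$$

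Now integrate in s. The last term gains a factor 1/T, because dσ_s = T ds. Integrating also in ω and using (8), we obtain

$$\int_{\{x(\omega)\in I\}}\int_0^{\frac14-|x|}|v(\omega,x+s)-v(\omega,x-s)|^2\,ds\,d\omega\le\frac CT\,E(u).\tag{10}$$

*Step 3: v is nearly constant.* By (9) and the triangle inequality, (10) also holds with $\bar v$ in place of v. The push-forward of dω under ω ↦ x(ω) has density c(1−4x²)^{(m−3)/2}, which is bounded below on I. The map (x,s) ↦ (x−s, x+s) has constant Jacobian, and it covers all pairs y < y′ in I. Hence

$$\int_I\int_I|\bar v(y)-\bar v(y')|^2\,dy\,dy'\le\frac CT\,E(u).$$

Together with (9), this gives

$$\int_I\int_S|v-\alpha|^2\,d\omega\,dy\le\frac CT\,E(u).\tag{11}$$

*Step 4: the interior.* For 0 < r < ½, the Cauchy–Schwarz inequality along a ray and (5) give

$$\beta(r\omega,y)\,r^{m-1}\,|u(r\omega,y)-v(\omega,y)|^2\le\int_0^{1/2}\beta(t\omega,y)\,|\nabla_qu(t\omega,y)|^2\,t^{m-1}dt .$$

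Integration in r, ω and y shows that ∬β|u−v|² dq dy ≤ E(u). By (6) and (11),

$$\int_I\int_U\beta\,|v-\alpha|^2\,dq\,dy\le T\int_I\int_S|v-\alpha|^2\,d\omega\,dy\le C\,E(u).$$

These two estimates prove the proposition. ∎

### 2.4. Proof of Theorem 1

Smooth functions are dense in H¹(Ω), so Proposition 5 gives μ₁(Ω) ≥ c. The layer 0 < σ < 1 has Euclidean volume at least c/b, and β ≥ e⁻²Tb on it. Hence |Ω| ≥ cT. Convexity and the diameter bound were proved in §2.2.

Given V > 0, multiply the metric by ε², where ε = (V/|Ω|)^{1/n}. The domain then has volume V and μ₁ ≥ cε⁻², and the manifold has sec ≤ −ε⁻². Since ε → 0 as T → ∞, the last assertion follows. ∎

## 3. Dimension two

We use Szegő's conformal transplantation [22] and Bandle's area comparison [3]. For the magnetic problem we use a gauge built from a Green function, as in [18].

The additional ingredient is to replace the Riemann map by Koebe's circular slit maps (see [19, Ch. VII]) and to let their center pass through the holes. Almost every level curve is then a Jordan curve, so the isoperimetric inequality applies to it. The possible centers fill a disk, so the degree argument for centering still works.

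### 3.1. The model disk

Condition (1) implies κ|Ω| ≤ 2π. Put

$$\Phi(a)=\frac a{4\pi-\kappa a},\qquad\gamma=\Phi(|\Omega|).$$

The function Φ is increasing on [0, |Ω|]. Represent Ω\* as the unit disk 𝔻 with the metric

$$\ell_*(r)^2|dw|^2,\qquad\ell_*(r)^2=\frac{4\gamma}{(1+\kappa\gamma r^2)^2},\qquad w=re^{i\theta}.$$

The area a_\*(r) of {|w| < r} satisfies

$$\Phi(a_*(r))=\gamma r^2,\qquad(2\pi r\ell_*)^2=2\pi r\,a_*'=a_*(4\pi-\kappa a_*).\tag{12}$$

For 0 < ν ≤ 1, let Λ_ν and f = f_ν > 0 be the lowest eigenvalue and eigenfunction of

$$-\frac1r(rf')'+\frac{\nu^2}{r^2}f=\Lambda\,\ell_*^2f,\qquad f\sim r^\nu\ \text{ as }r\to0,\qquad f'(1)=0 .$$

Then

$$2\pi\int_0^1\Big(f'^2+\frac{\nu^2}{r^2}f^2\Big)r\,dr=\Lambda_\nu\int_{\Omega^*}f^2 .\tag{13}$$

Separation of variables gives the standard identities μ₁(Ω\*) = μ₂(Ω\*) = Λ₁ and, for 0 < ν ≤ ½, λ₁(Ω\*,o,ν) = Λ_ν; see [2, 3, 12].

The function f is strictly increasing. Indeed,

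$$r(rf')'=(\nu^2-\Lambda_\nu r^2\ell_*^2)f,$$

and rℓ_\* is strictly increasing by (12) and κ|Ω| ≤ 2π. So rf′ first increases and then decreases. It vanishes at both endpoints, and is therefore positive on (0,1).

### 3.2. Slit maps with a moving center

By uniformization, identify Σ conformally with the closed unit disk. Then Ω = 𝔻∖(H₁∪…∪H_k), where the H_j are the holes.

**Lemma 6.** *There are holomorphic functions F_p on Ω, for |p| ≤ 1, with the following properties.*

*(i) For each z ∈ Ω, the map p ↦ F_p(z) is continuous. If |p| = 1, then F_p ≡ −p.*

*(ii) If |p| < 1, then F_p is injective and smooth up to ∂Ω. Its modulus is 1 on ∂𝔻, and is a constant less than 1 on each ∂H_j.*

*(iii) If |p| < 1, there is r₀ ∈ [0,1) such that F_p(Ω) coincides with {r₀ < |w| < 1} outside the origin and finitely many circles centered at the origin.*

*(iv) The function F_p(z)/(z−p) has a holomorphic logarithm on Ω.*

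*Proof.* Let

$$G(z,p)=-\log\left|\frac{z-p}{1-\bar pz}\right| .$$

Let G_Ω(z,p) be the Dirichlet Green function of Ω with the same singularity, extended by zero for p ∉ Ω. Let h_j be the continuous function on the closed disk that is harmonic in Ω, equals 1 on H_j, and vanishes on ∂𝔻 and on the other holes. The matrix P_{ij} = ∫_Ω ∇h_i·∇h_j is positive definite. Define

$$\psi_p(z)=G_\Omega(z,p)+2\pi\sum_{i,j}(P^{-1})_{ij}\,h_i(z)\,h_j(p),\qquad v_p=G(\cdot,p)-\psi_p .$$

The function ψ_p vanishes on ∂𝔻 and is constant on each ∂H_j. The function v_p is harmonic in Ω.

The functions G(·,p) − G_Ω(·,p) are nonnegative and harmonic in Ω. At each point of Ω they depend continuously on p. By Harnack's inequality, p ↦ v_p is therefore continuous for locally uniform convergence in Ω. For |p| = 1 we have v_p = 0.

We next compute fluxes through ∂H_i, using the normal that points out of Ω. The flux of h_j is P_{ij}.

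- If p ∈ Ω, the flux of G_Ω(·,p) is −2πh_i(p). So ψ_p has flux zero, as does G(·,p).
- If p is interior to H_j, both ψ_p and G(·,p) have flux 2πδ_{ij}.

In both cases v_p has a single-valued harmonic conjugate. By continuity of periods, this holds for all p.

Fix z₀ ∈ Ω. Let k_p be holomorphic on Ω with Re k_p = v_p and Im k_p(z₀) = 0, and set

$$F_p(z)=\frac{z-p}{1-\bar pz}\,e^{k_p(z)} .$$

Properties (i) and (iv) follow, and |F_p| = e^{−ψ_p}.

As p ranges over one hole, ψ_p does not change, so F_p changes only by a constant of modulus one. To prove (ii) and (iii) we may therefore assume p ∉ ∂Ω. Then F_p is smooth up to the boundary and maps each boundary curve into a circle centered at 0. With the counterclockwise orientation, the image curve winds about 0 once for ∂𝔻 and for a hole containing p. For every other hole the winding number is zero.

Let r₀ = 0 if p ∈ Ω. If p ∈ H_j, let r₀ be the value of |F_p| on ∂H_j. By the argument principle, a point w ≠ 0 off these circles has

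$$\mathbf 1_{\{|w|<1\}}-\mathbf 1_{\{|w|<r_0\}}$$

preimages, counted with multiplicity. Since F_p is nonconstant and hence open, it follows that r₀ < 1, that F_p is injective with values in 𝔻, and that (iii) holds.

In particular ψ_p > 0 in Ω. If ψ_p vanished on some ∂H_j, Hopf's lemma would make its flux there negative, contrary to the computation above. This completes the proof of (ii). ∎

### 3.3. Comparison of masses

We use the Bol–Fiala–Alexandrov isoperimetric inequality [7, §2], [9]. It states that a smooth Riemannian disk with K ≤ κ, area 𝒜 and boundary length L satisfies

$$L^2\ge\mathcal A\,(4\pi-\kappa\mathcal A).\tag{14}$$

**Lemma 7.** *For |p| < 1 and 0 < ν ≤ 1,*

$$\int_\Omega f_\nu(|F_p|)^2\ge\int_{\Omega^*}f_\nu^2 .$$

*If equality holds, then Ω has no holes, and F_p is an isometry onto Ω\* taking p to o.*

*Proof.* Write F = F_p and f = f_ν. Let ℓ(w)²|dw|² be the metric of Ω transported by F, and let a(r) be the area of {z ∈ Ω : |F(z)| < r}. The function a is absolutely continuous. It vanishes on [0,r₀], is positive on (r₀,1], and satisfies a(1) = |Ω|.

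For all but finitely many r ∈ (r₀,1), the set Γ_r = {|F| = r} is a smooth Jordan curve in Ω, mapped by F onto the whole circle |w| = r. By Cauchy–Schwarz, its length L(r) satisfies

$$L(r)^2=\Big(r\int_0^{2\pi}\ell\,d\theta\Big)^2\le2\pi r^2\int_0^{2\pi}\ell^2\,d\theta=2\pi r\,a'(r).\tag{15}$$

The curve Γ_r bounds a disk D_r ⊂ Σ. Let 𝒜(r) be its area. The set Ω∖Γ_r has two components. On the outer one |F| > r, because |F| = 1 on ∂𝔻. Hence {|F| < r} ⊂ D_r, and a(r) ≤ 𝒜(r) ≤ |Σ|. By (1),

$$\mathcal A(4\pi-\kappa\mathcal A)-a(4\pi-\kappa a)=(\mathcal A-a)\big(4\pi-\kappa(\mathcal A+a)\big)\ge0 .\tag{16}$$

The last factor is strictly positive, since a(r) < |Ω|.

Combining (14), (15) and (16) gives

$$2\pi r\,a'\ge a(4\pi-\kappa a),\qquad\text{that is,}\qquad\frac d{dr}\log\Phi(a(r))\ge\frac2r .$$

Integrate from r to 1 and use (12). This gives Φ(a(r)) ≤ γr² = Φ(a_\*(r)), so a ≤ a_\* on [0,1]. Therefore

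$$\int_\Omega f(|F|)^2-\int_{\Omega^*}f^2=\int_0^1(f^2)'\,(a_*-a)\,dr\ge0 .$$

Suppose equality holds. Since (f²)′ > 0 on (0,1), we get a = a_\*. Then r₀ = 0, and (15) and (16) are equalities for almost every r. Equality in (16) gives 𝒜 = a. For r near 1 the disk D_r contains every hole, by Lemma 6(ii), so there are no holes. Equality in (15) shows that ℓ is radial, and a = a_\* then gives ℓ = ℓ_\*. Finally, F(p) = 0. ∎

### 3.4. Proof of Theorem 2

**The Neumann inequality.** Let W(re^{iθ}) = f₁(r)e^{iθ}, a smooth eigenfunction of Ω\*. By Lemma 6(i) and dominated convergence, the map

$$p\longmapsto\int_\Omega W\circ F_p\ \in\mathbb C$$

is continuous on the closed unit disk. On the unit circle it equals −f₁(1)|Ω|p. By degree theory it vanishes at some p with |p| < 1.

For this p, write W∘F_p = u₁ + iu₂. Both u₁ and u₂ have mean zero. The Dirichlet integral is conformally invariant, and F_p(Ω) agrees with an annulus or a disk up to a null set. Hence ∫_Ω⟨∇u₁,∇u₂⟩ = 0, and by (13),

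$$\int_\Omega|\nabla u_1|^2=\int_\Omega|\nabla u_2|^2=\pi\int_{r_0}^1\Big(f_1'^2+\frac{f_1^2}{r^2}\Big)r\,dr\le\frac{\Lambda_1}2\int_{\Omega^*}f_1^2 .$$

The variational principle for reciprocal sums [13] applies to mean-zero functions with orthogonal gradients. Together with Lemma 7 it gives

$$\frac1{\mu_1(\Omega)}+\frac1{\mu_2(\Omega)}\ge\sum_{j=1}^2\frac{\int_\Omega u_j^2}{\int_\Omega|\nabla u_j|^2}\ge\frac2{\Lambda_1}\cdot\frac{\int_\Omega f_1(|F_p|)^2}{\int_{\Omega^*}f_1^2}\ge\frac2{\Lambda_1}.$$

This is (2).

**The Aharonov–Bohm inequality.** By gauge invariance and complex conjugation we may assume 0 < ν ≤ ½. Let p be the given pole. By Lemma 6(iv), the form ν d arg F_p differs from A by an exact form on Ω∖{p}. We may therefore take A = ν d arg F_p.

For u = f_ν(|F_p|), conformal invariance, (13) and Lemma 7 give

$$\int_\Omega|du-iuA|^2=2\pi\int_{r_0}^1\Big(f_\nu'^2+\frac{\nu^2}{r^2}f_\nu^2\Big)r\,dr\le\Lambda_\nu\int_{\Omega^*}f_\nu^2\le\Lambda_\nu\int_\Omega u^2 .$$

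This is (3).

Equality in (2) or (3) forces equality in Lemma 7, which gives the asserted isometry. The converse statements are immediate. ∎

Corollary 3 follows from Theorem 2. In case (a), condition (1) is automatic. In case (b), it holds because |Σ| ≤ 4π − |Ω|.

For background on the eigenvalue comparison theorems discussed here, see [8].
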